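\documentclass[a4paper,twoside]{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lema}{Lemma}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Sl}{\operatorname{Sl}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\ord}{\operatorname{ord}}

\title{Dicritical Foliations without Invariant Hypersurface that Do Not Come from Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct germs of codimension one holomorphic foliations on $(\C^n,0)$, $n\geq 3$, that have no invariant hypersurface, although their restriction to every compact dicritical divisor has a meromorphic first integral. They are not meromorphic pull-backs of foliations on surfaces. Hence Jouanolou's phenomenon is not the only obstruction in Thom's question, and the local counterpart of Brunella's pull-back conjecture is false. The examples come from a realization theorem, in which the invariant hypersurfaces correspond to the finite orbits of a prescribed family of correspondences of the projective line. We also obtain, for each $n\geq3$, a germ without invariant hypersurface that is not a pull-back from any dimension smaller than $n$.
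\end{abstract}

\section{Introduction}
This paper deals with Thom's question on the existence of invariant hypersurfaces for germs of codimension one holomorphic foliations. We exhibit an obstruction that cannot be seen on any single component of the exceptional divisor. Our main result is the following one.
\begin{quote}
\textbf{Theorem \ref{teo:main}.} For every $n\geq 3$, there is a germ of foliation $\F$ on $(\C^n,0)$ such that:
\begin{enumerate}
\item It has no invariant hypersurface, not even a formal one.
\item After blowing-up a linear subspace of codimension two, it has a local meromorphic first integral at every point. On any modification, its restriction to each compact dicritical divisor has a meromorphic first integral.
\item It does not come from dimension two and it is not transversely projective.
\end{enumerate}
\end{quote}
The expression ``to come from dimension $m$'' covers all the meromorphic pull-backs of foliations on $m$-dimensional manifolds, algebraic or not. It also covers the foliations containing the fibers of $m$ independent meromorphic functions.

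Invariant hypersurfaces always exist in dimension two, by Camacho and Sad \cite{Cam-S}, and for non-dicritical germs in higher dimension, by Cano and Cerveau \cite{Can-C} and Cano and Mattei \cite{Can-M}. Jouanolou \cite{Jou} gave dicritical germs on $(\C^3,0)$ without invariant surface: they are cones over foliations of $\PP^2$ without invariant algebraic curves. To our knowledge, all the published examples are obtained in this way or by pulling back such foliations of surfaces. This suggests two natural expectations.

The first one is that invariant hypersurfaces exist when the compact dicritical divisors carry enough invariant algebraic curves. Molina-Samper \cite{Mol} proved that isolated invariant branches are algebraic for complex hyperbolic foliations of weak toric type on projective toric surfaces. Cano and Molina-Samper \cite{Can-MS} deduced that complex hyperbolic germs of toric type on $(\C^3,0)$ have an invariant surface. The log canonical case in dimension three is due to Spicer and Svaldi \cite{Spi-S}. The most favorable situation is the one where the restrictions to the compact dicritical components have meromorphic first integrals. The existence of an invariant surface in that situation is quoted as a known fact in \cite{Fer-M-N}, with a reference to Rebelo and Reis. Theorem \ref{teo:main} shows that it fails without further hypotheses. (We do not discuss the particular foliations spanned by commuting vector fields, which are the subject of \cite{Reb-R}.)

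The second expectation is that Jouanolou's construction is essentially the only one. For foliations on $\PP^n$, Brunella conjectured that either there is an invariant algebraic hypersurface or the foliation is a rational pull-back from $\PP^2$. A stronger conjecture says that the foliation is transversely projective or such a pull-back (see \cite{Cer,CLLPT}). A parallel with dicritical germs of small multiplicity is drawn in \cite{Cer-L-R}. By Theorem \ref{teo:main}, the local counterparts of both statements are false. In fact, no reduction of the dimension is possible:
\begin{quote}
\textbf{Theorem \ref{teo:dimension}.} For every $n\geq 3$, there is a germ of foliation on $(\C^n,0)$ without formal invariant hypersurface that does not come from any dimension $m<n$.
\end{quote}

The new obstruction is dynamical. Let us call a rational function $f:\PP^1\to\PP^1$ of degree at least two \emph{admissible} if each of its fibers contains a non-critical point. Given admissible functions $f_1,\ldots,f_r$, we identify two points $u,u'$ when, for some $i$, they are non-critical for $f_i$ and $f_i(u)=f_i(u')$. The classes of the equivalence relation generated in this way are the \emph{orbits} of the family.
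\begin{quote}
\textbf{Theorem \ref{teo:realization}.} For every $n\geq3$ and every finite family of admissible functions, there is a germ of foliation on $(\C^n,0)$ with property 2 above, whose formal invariant hypersurfaces are convergent and in bijection with the finite orbits of the family.
\end{quote}

The construction takes place around a rational curve $\Gamma$, the fiber over the origin of a blowing-up. Along $\Gamma$ the foliation is transversely radial, so that its local invariant hypersurfaces are labeled by a slope $u\in\PP^1$. At finitely many points of $\Gamma$ we insert a ``block'' with a meromorphic first integral, inside which the slopes $u,u'$ with $f_i(u)=f_i(u')$ belong to the same irreducible hypersurface. An invariant hypersurface has finitely many slopes, and thus it can only exist if there is a finite orbit. The idea of gluing germs along a rational curve and then straightening its neighborhood was used by Loray \cite{Lor} to obtain normal forms. Here the straightening is provided by a theorem of Kodaira \cite{Kod}.

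Our germs are analytic and we do not claim that they are algebraic, so the global conjectures are not affected. We do not address either the local alternative of Cano and Ravara-Vago \cite{Can-R}, which concerns the germs of curves contained in the leaves.

\section{Generalities on Invariant Hypersurfaces}
All our foliations are holomorphic, singular and of codimension one. A foliation is locally generated by an integrable holomorphic one-form whose coefficients have no common factor. Every nonzero integrable meromorphic one-form defines a foliation. First integrals are always non-constant. The letter $\BB$ stands for a ball around $0\in\C^n$, that we shrink when needed.

\subsection{Formal invariant hypersurfaces}
\begin{defin}
An irreducible series $g\in\C[[x_1,\ldots,x_n]]$ is \emph{invariant for a one-form} $\omega$ if $g$ divides $\omega\wedge dg$. A \emph{formal invariant hypersurface} of a germ of foliation is such a series, up to a unit, where $\omega$ is a generator of the foliation.
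\end{defin}
The irreducible factors of a convergent series are convergent, up to units. Hence a foliation without formal invariant hypersurface has no analytic one.

\begin{rem}\label{rem:factors}
If a nonzero series $g$ divides $\omega\wedge dg$, then all its irreducible factors are invariant for $\omega$. The series invariant for a multiple $e\,\omega$ are the ones invariant for $\omega$ and the irreducible factors of $e$. The same remarks apply to polynomials.
\end{rem}

\begin{lema}\label{lema:pencil}
Let $H_0,H_1$ be coprime germs of holomorphic functions, with $H_1/H_0$ non-constant. The formal invariant hypersurfaces of the foliation $d(H_1/H_0)=0$ are the irreducible factors of the series $c_0H_0+c_1H_1$, where $[c_0:c_1]\in\PP^1$.
\end{lema}
\begin{proof}
Let $g^kH$ be a member of the pencil, with $g$ irreducible, $k\geq1$ and $g\nmid H$. Let $H'$ be another member. The foliation is defined by $kHH'dg+g(H'dH-HdH')$. This form is not divisible by $g$, and $g$ is invariant for it.

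Conversely, let $g$ be invariant and assume that $g\nmid H_0$. We may suppose that $g$ is a Weierstrass polynomial in $x_n$. The fraction field $L$ of $\C[[x]]/(g)$ is a finite extension of that of $\C[[x_1,\ldots,x_{n-1}]]$. For $i<n$, the derivation $\partial_i$ extends to $L$ as $\partial_i-(\partial_ig/\partial_ng)\partial_n$. By invariance, these derivations annihilate the class $h\in L$ of $H_1/H_0$. Then they annihilate the coefficients of the minimal polynomial of $h$, which are therefore constant. Hence $h\in\C$.
\end{proof}

A germ of foliation is \emph{transversely projective} if it is defined by a meromorphic form $\omega_0$ and there are meromorphic forms $\omega_1,\omega_2$ with $d\omega_0=\omega_0\wedge\omega_1$, $d\omega_1=\omega_0\wedge\omega_2$ and $d\omega_2=\omega_1\wedge\omega_2$. The next argument is well known (see \cite{CLLPT}).

\begin{lema}\label{lema:projective}
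A transversely projective germ $\F$ has an invariant hypersurface.
\end{lema}
\begin{proof}
Near a regular point with a submersive first integral $y$, the triple is gauge equivalent to a unique triple $(dy,0,\varphi(y)dy)$, with $\varphi$ meromorphic. The poles of the functions $\varphi$ form an invariant hypersurface of $\BB\setminus\operatorname{Sing}(\F)$, which extends to $\BB$ by the Remmert--Stein theorem. If it does not pass through the origin, we can assume that it is empty. Then we have a regular transverse projective structure on the simply connected set $\BB\setminus\operatorname{Sing}(\F)$. Its developing map is a meromorphic first integral, which extends to $\BB$ by Levi's theorem. We conclude by Lemma \ref{lema:pencil}.
\end{proof}

\subsection{Dicritical divisors and pull-backs}
A \emph{modification} is a proper bimeromorphic morphism $\rho:N\to\BB$, where $N$ is nonsingular. Any two modifications are dominated by a third one. A \emph{compact dicritical divisor} of a germ $\F$ is an irreducible hypersurface $D$ of a modification, contained in $\rho^{-1}(0)$ and not invariant for $\rho^*\F$. There is an induced foliation $\F|_D$ on it.

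\begin{defin}
The germ $\F$ is \emph{dicritically integrable} if it has compact dicritical divisors and, for each such divisor $D$ in any modification, the foliation $\F|_D$ has a meromorphic first integral on $D$.
\end{defin}

\begin{defin}\label{def:comes}
The germ $\F$, generated by $\omega$, \emph{comes from dimension $m$} if there are a modification $\rho:N\to\BB$, a connected complex manifold $Y$ of dimension $m$ and a holomorphic map $\phi:N\to Y$ such that $\ker d\phi\subset\ker\rho^*\omega$ at generic points.
\end{defin}
This holds when $\F$ is the pull-back of a foliation on $Y$ by a meromorphic map. It also holds, with $Y=(\PP^1)^m$, when there are meromorphic germs $h_1,\ldots,h_m$ with $dh_1\wedge\cdots\wedge dh_m\neq0$ and $\omega\wedge dh_1\wedge\cdots\wedge dh_m=0$.

\section{Radial Blocks}
From now on $n\geq3$. In this section we take coordinates $(z,t,s)$ on $\C^n$, where $z=(z_0,z_1)$, $t=(t_1,\ldots,t_{n-3})$ and $s\in\C$. The \emph{axis} is the line $z=t=0$. We denote by $(z)$ the ideal generated by $z_0,z_1$ and we put
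$$
\vartheta=z_0dz_1-z_1dz_0,\qquad \ell_u=z_1-uz_0\ \ (u\in\C),\qquad \ell_\infty=z_0.
$$
Given a nonzero $g\in\C[[z,t,s]]$, let $\ini(g)\in\C[[s]][z,t]$ be its homogeneous part of lowest degree in the variables $(z,t)$. The set of \emph{slopes} of $g$ is
$$
\Sl(g)=\{u\in\PP^1;\ \ell_u\text{ divides }\ini(g)\}.
$$
It is finite and $\Sl(gg')=\Sl(g)\cup\Sl(g')$.

\subsection{Blocks and their slope function}
\begin{defin}
A \emph{block} is a germ of foliation at the origin defined by an integrable holomorphic form $s^k\vartheta+\omega'$, where $k\geq0$ and the coefficients of $\omega'$ belong to $(z)^3$. The block is \emph{axial} if each of its formal invariant hypersurfaces $g$ contains the axis, that is, $g(0,0,s)=0$.
\end{defin}

\begin{lema}\label{lema:straight}
Given a block, there are holomorphic functions $Z_0,Z_1$ on a neighborhood of the punctured axis $\{z=t=0,\ 0<|s|<\varepsilon\}$, such that $Z_j\equiv z_j$ modulo $(z)^2$ and $U=Z_1/Z_0$ is a first integral.
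\end{lema}
\begin{proof}
Let us blow-up $z=0$ and let $D^*$ be the part $s\neq0$ of the exceptional divisor. In the chart $z_1=uz_0$, the foliation is defined by a form $s^kdu+z_0\omega''$, with $\omega''$ holomorphic. The other chart is similar. So the foliation is regular and transverse to $D^*$ along $D^*$, where it induces $du=0$. Hence, near each point of $D^*$, there is a unique first integral $U$ with values in $\PP^1$ whose restriction to $D^*$ is $u$. By uniqueness, $U$ is defined on a neighborhood of $D^*$.

The hypersurface $U=0$ is a graph $u=z_0\,\alpha(z_0,t,s)$. Put $Z_1=z_1-z_0^2\alpha$ and $Z_0=Z_1/U$. The function $Z_0$ is holomorphic near $D^*$, and $Z_0-z_0$ vanishes to order two along $D^*$, as one sees in both charts. Then $Z_0$ descends to a holomorphic function congruent to $z_0$ modulo $(z)^2$.
\end{proof}
We call $U$ the \emph{slope function} of the block. Blocks can be produced from algebraic foliations as follows.

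\begin{lema}\label{lema:source}
Let $\Omega=\sum_{j=0}^mA_jdX_j$ be an integrable form whose coefficients are homogeneous polynomials of degree $k-1$, with $\sum X_jA_j=0$. Let $\gamma:\C^2\to\C^{m+1}$ be a homogeneous polynomial map of degree $e\geq1$ with $\gamma^*\Omega=W(z)\vartheta\neq0$. Let $V(z,t)$ be a polynomial map to $\C^{m+1}$ such that the components of $W^2V$ belong to $(z)^{e+2}$, and put
$$
\Phi=s\,\gamma(z)+W(z)^2\,V(z,t).
$$
Then $\Phi^*\Omega$ defines a block.
\end{lema}
\begin{proof}
The polynomial $W$ is homogeneous of degree $ke-2$, and $(s\gamma)^*\Omega=s^kW\vartheta$, because $\sum X_jA_j=0$. The difference $\Phi^*\Omega-(s\gamma)^*\Omega$ is a linear combination of products of $k$ components of $s\gamma$ or $W^2V$, one of which is differentiated. In each product, at least one factor comes from $W^2V$. Hence these products are divisible by $W$ and have their coefficients in $(z)^{ke+1}$. It follows that $\Phi^*\Omega/W=s^k\vartheta+\omega'$, with the coefficients of $\omega'$ in $(z)^3$.
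\end{proof}

\subsection{The block of a rational function}
Let $f$ be an admissible function of degree $d$. We consider the partition of $\PP^1$ into \emph{$f$-classes}: each critical point is a class, and the non-critical points of each fiber form a class. The orbits of $f_1,\ldots,f_r$ are the minimal non-empty sets that are unions of $f_i$-classes for every $i$.

\begin{prop}\label{prop:rational}
There is an axial block $\mathcal B_f$ with the following properties:
\begin{enumerate}
\item It has a rational first integral $h$, and $h=f(U)$ near the punctured axis.
\item Its formal invariant hypersurfaces are convergent, and $g\mapsto\Sl(g)$ is a bijection between them and the $f$-classes.
\end{enumerate}
\end{prop}
\begin{proof}
Write $f(z_1/z_0)=P/Q$, where $P,Q$ are coprime binary forms of degree $d$. We have $QdP-PdQ=W\vartheta$, where $W$ has degree $2d-2$. A point of ramification index $\nu$ is a zero of $W$ of order $\nu-1$. The ideal $(P,Q)$ contains all the binary forms of degree at least $2d-1$. So there are forms $A,B$ of degree $3d-4$ with
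\begin{equation}\label{eq:bezout}
PB-QA=W^2.
\end{equation}
We put
$$
h=\frac{sP+W^2A}{sQ+W^2B}.
$$
Since $7d-8\geq d+2$, Lemma \ref{lema:source} applies to $\Omega=X_0dX_1-X_1dX_0$, $\gamma=(Q,P)$ and $V=(B,A)$. Thus $dh=0$ is a block $\mathcal B_f$. After blowing-up $z=0$, the first integrals $h$ and $f(U)$ have the same restriction $f(u)$ to the transverse hypersurface $D^*$. Hence they coincide.

For $c\in\C$, put $P_c=P-cQ$ and $A_c=A-cB$. Put also $P_\infty=Q$ and $A_\infty=B$. We write $P_c=C_cR_c$, where $C_c$ collects the multiple linear factors and $R_c$ the simple ones. The form $R_c$ is not constant, by admissibility. It is prime to $W$, and then it is prime to $A_c$, by \eqref{eq:bezout}. Moreover $C_c$ divides $W^2$, since $\nu\leq2(\nu-1)$ for $\nu\geq2$. The members of the pencil of $h$ are
$$
sP_c+W^2A_c=C_c\,G_c,\qquad G_c=sR_c+(W^2/C_c)A_c.
$$
The polynomial $G_c$ is irreducible, since it has degree one in $s$ and coprime coefficients. It is quasi-homogeneous for the weight $6d-8$ on $s$ and the weight one on the other variables. Taking weighted initial forms, we see that it is also irreducible as a formal series. It vanishes on the axis and $\ini(G_c)=sR_c$, so $\Sl(G_c)$ is the set of non-critical points of $f^{-1}(c)$. The factors of $C_c$ are the forms $\ell_u$, where $u$ is a critical point in $f^{-1}(c)$. In particular, distinct members of the pencil are coprime, and Lemma \ref{lema:pencil} ends the proof.
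\end{proof}

\section{Gluing Blocks along a Rational Curve}
Take coordinates $(b,q)$ on $\C^n$, where $b=(b_0,b_1,\ldots,b_{n-2})$. Let $\pi:M\to\C^n$ be the blowing-up with center $b_1=q=0$. The map $s=b_1/q:M\to\PP^1$ identifies the curve $\Gamma=\pi^{-1}(0)$ with $\PP^1$. We denote by $I$ the ideal sheaf of $\Gamma$. The morphism
$$
\beta=(b,s):M\to\C^{n-1}\times\PP^1
$$
is an isomorphism over $\PP^1\setminus\{0\}$. Near $s=0$, we have the coordinates $(b_0,q,b_2,\ldots,b_{n-2},s)$ on $M$, with $b_1=sq$.

Let us fix distinct points $a_1,\ldots,a_r\in\C^*\subset\Gamma$. The other points of $\Gamma$ are called \emph{ordinary}.

\begin{prop}\label{prop:gluing}
Given blocks $\mathcal B_1,\ldots,\mathcal B_r$, there is a germ of foliation $\F$ on $(\C^n,0)$ whose transform $\F'=\pi^*\F$ satisfies:
\begin{enumerate}
\item At each $a_i$, there are coordinates $(z,t,s-a_i)$, with $(z,t)\equiv b$ modulo $I^2$, in which $\F'$ is the block $\mathcal B_i$.
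\item There is a meromorphic first integral $U$ on a neighborhood of the set of ordinary points. It agrees with the slope function of $\mathcal B_i$ near $a_i$.
\item At each ordinary point, we can write $U=Z_1/Z_0$, where $Z_j\equiv b_j$ modulo $I^2$ and all the formal series $\ell_u(Z_0,Z_1)$, $u\in\PP^1$, are irreducible.
\item The exceptional divisor of $\pi$ is not invariant.
\end{enumerate}
\end{prop}
\begin{proof}
We translate the coordinate $s$ of $\mathcal B_i$, so that the block is centered at $s=a_i$. Choose $\varepsilon>0$ such that the discs $|s-a_i|\leq\varepsilon$ are disjoint, do not contain $0$, and are small enough for Lemma \ref{lema:straight}. As an outer chart, we take a neighborhood of
$$
\{0\}\times\{s\in\PP^1;\ |s-a_i|>\varepsilon/2\text{ for all }i\}
$$
in $\C^{n-1}\times\PP^1$, with coordinates $(Z_0,Z_1,t,s)$ and with the foliation $d(Z_1/Z_0)=0$. We attach to it a neighborhood of the disc $|s-a_i|<\varepsilon$ of the axis of $\mathcal B_i$. The attaching map, along the annulus $\varepsilon/2<|s-a_i|<\varepsilon$, is
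$$
(z,t,s)\mapsto\big(Z_0(z,t,s),Z_1(z,t,s),t,s\big),
$$
given by Lemma \ref{lema:straight}. After shrinking the charts around their axes, we obtain a foliated complex manifold $X$. It has a submersion $s:X\to\PP^1$, with a section $\Gamma_0$ formed by the axes. The attaching maps are tangent to the identity along $\Gamma_0$, and hence the normal bundle $\mathcal N$ of $\Gamma_0$ is trivial.

We have $H^1(\Gamma_0,\mathcal N)=0$. By Kodaira's theorem \cite{Kod}, the curve $\Gamma_0$ belongs to an analytic family of compact curves $\Gamma_b\subset X$, $b\in(\C^{n-1},0)$, whose characteristic map is an isomorphism from $\C^{n-1}$ onto $H^0(\Gamma_0,\mathcal N)$. The curves $\Gamma_b$ are sections of $s$, and a nonzero section of $\mathcal N$ vanishes nowhere. So the evaluation map
$$
(\C^{n-1},0)\times\PP^1\to X,\qquad (b,s)\mapsto\Gamma_b(s)
$$
is an isomorphism onto a neighborhood of $\Gamma_0$. We use it to identify both spaces.

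The parameter $b$ can be replaced by any coordinate system on the fiber $s=0$. We choose it in such a way that, on this fiber,
\begin{equation}\label{eq:fiber}
Z_0=b_0,\qquad Z_1=b_1+b_0^2,\qquad t=(b_2,\ldots,b_{n-2}).
\end{equation}
In each chart, the coordinates $(z,t)$ or $(Z_0,Z_1,t)$ have the form $L(s)b+O(\|b\|^2)$. The matrices $L(s)$ agree on the overlaps and define a holomorphic function on $\PP^1$. Hence $L(s)=L(0)$ is the identity.

Let $\F'$ be the pull-back by $\beta$ of the foliation of $X$. It is defined on $\pi^{-1}(\BB)$. It induces a foliation on $\BB$ minus the center of $\pi$, which extends to a foliation $\F$ on $\BB$ by Levi's theorem. Properties 1 and 2 hold by construction. Property 3 is clear outside $s=0$, since there the hypersurfaces $\ell_u(Z_0,Z_1)=0$ are nonsingular.

Near $s=0$, the functions $Z_0-b_0$ and $Z_1-b_1-b_0^2$ belong to the ideal $s\,(b)^2$, by \eqref{eq:fiber}. In the coordinates of $M$, this gives
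$$
Z_0=b_0+(\text{order}\geq3),\qquad Z_1=b_0^2+sq+(\text{order}\geq3).
$$
For $u\neq0$, the series $\ell_u(Z_0,Z_1)$ has order one. The series $Z_1$ is irreducible, since so is its tangent cone. This proves property 3. None of these series is $q$ times a unit, and property 4 follows from Lemma \ref{lema:pencil}.
\end{proof}

\section{Invariant Hypersurfaces and Finite Orbits}
In this section $\F$ is a germ given by Proposition \ref{prop:gluing}.

\subsection{Slopes of an invariant hypersurface}
Let $a\in\Gamma$ and let $\C_a$ be the field of formal Laurent series on $\Gamma$ at $a$. A nonzero formal germ $g$ on $M$ at $a$ has an initial form for the $I$-adic filtration. We see it as an element of $\C_a[b]$, writing $q=b_1/s$ if needed. We define $\Sl(g)$ as the set of $u\in\PP^1$ such that $\ell_u(b_0,b_1)$ divides this initial form. At the points $a_i$, this is the previous definition, by property 1 of Proposition \ref{prop:gluing}.

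At an ordinary point, the formal invariant hypersurfaces of $\F'$ are the $\ell_u(Z_0,Z_1)$, by Lemma \ref{lema:pencil}. They contain $\Gamma$, and the only slope of $\ell_u(Z_0,Z_1)$ is $u$.

Now, let $g\in\C[[b,q]]$ be a nonzero series and let $\nu$ be its order with respect to the ideal $(b_1,q)$. Its strict transform $\tilde g$ is $g/q^\nu$ over $s\neq\infty$ and $g/b_1^\nu$ over $s\neq0$. These expressions are power series in the generators of $I$, whose coefficients are polynomials in $s$ and in $1/s$, respectively. They differ by the factor $s^\nu$. Thus, up to a power of $s$, the initial form of $\tilde g$ is the same element of $\C(s)[b]$ at all the points of $\Gamma$. Its set of slopes does not depend on the point, and we denote it by $\Lambda(g)$.

\begin{prop}\label{prop:slopes}
Assume that the blocks are axial and let $g$ be a formal invariant hypersurface of $\F$. Then:
\begin{enumerate}
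\item The set $\Lambda(g)$ is finite and non-empty.
\item If $\mathcal B_i=\mathcal B_f$, then $\Lambda(g)$ is a union of $f$-classes.
\item If $g'$ is another formal invariant hypersurface, then $\Lambda(g)\cap\Lambda(g')=\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\omega$ be a generator of $\F$. At each point of $\Gamma$, the series $g\circ\pi$ divides $\pi^*\omega\wedge d(g\circ\pi)$. The form $\pi^*\omega$ is a generator of $\F'$ times a power of the equation of the exceptional divisor, and this equation does not divide $\tilde g$. By Remark \ref{rem:factors}, the irreducible factors of $\tilde g$ at any point of $\Gamma$ are formal invariant hypersurfaces of $\F'$. Statement 2 follows from this and from Proposition \ref{prop:rational}.

The restriction of $\tilde g$ to $\Gamma$ is a binary form of degree $\nu$. If $\nu=0$, it is the constant $g(0)=0$. In any case, it vanishes at some point of $\Gamma$. At this point $\tilde g$ has an irreducible factor, which contains $\Gamma$, since the blocks are axial. Then $\tilde g$ vanishes on the whole of $\Gamma$. In particular, it has a factor $\ell_u(Z_0,Z_1)$ at an ordinary point, and $u\in\Lambda(g)$. This proves statement 1.

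If $u\in\Lambda(g)\cap\Lambda(g')$, then $\ell_u(Z_0,Z_1)$ divides $\tilde g$ and $\tilde g'$ at an ordinary point $a$. But $g$ and $g'$ are coprime, so their strict transforms are coprime in the local ring at $a$ of the blowing-up of $\operatorname{Spec}\C[[b,q]]$. This ring is regular, and coprime elements remain coprime in its completion $\widehat{\mathcal O}_{M,a}$, by flatness. This is a contradiction.
\end{proof}

\subsection{Realization statement}
\begin{teo}\label{teo:realization}
Let $f_1,\ldots,f_r$ be admissible functions and let $n\geq3$. There is a germ of foliation $\F$ on $(\C^n,0)$ such that:
\begin{enumerate}
\item The transform $\pi^*\F$ has a local meromorphic first integral at each point, and $\F$ is dicritically integrable.
\item The formal invariant hypersurfaces of $\F$ are convergent, and $g\mapsto\Lambda(g)$ is a bijection between them and the finite orbits of $f_1,\ldots,f_r$.
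\end{enumerate}
\end{teo}
\begin{proof}
We apply Proposition \ref{prop:gluing} to the blocks $\mathcal B_{f_i}$. The local first integrals are $U$ at the ordinary points and the first integral $h_i$ of $\mathcal B_{f_i}$ at $a_i$. If we blow-up $\Gamma$, the function $U$ is not constant on the exceptional divisor, which is therefore a compact dicritical divisor.

Let $D$ be any compact dicritical divisor, in a modification $\rho$. Passing to a higher modification, we assume that $D$ is nonsingular and that $\rho=\pi\circ\rho'$. Since $D$ is not invariant, it is not contained in the zeros, the poles or a level set of a local meromorphic first integral. Hence these first integrals have non-constant restrictions to $D$. If $\rho'(D)$ is a point, we are done.

Otherwise $\rho'(D)=\Gamma$. Then $U$ induces a meromorphic first integral $U_D$ on the complement in $D$ of the fibers over $a_1,\ldots,a_r$. Near the fiber over $a_i$, the function $f_i(U_D)=h_i|_D$ is meromorphic. So $U_D$ locally satisfies a nontrivial polynomial equation with holomorphic coefficients. Its product by the leading coefficient is locally bounded, and $U_D$ extends meromorphically to $D$ by Riemann's theorem. This proves statement 1.

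Let $\Lambda$ be a finite orbit. For $a\in\Gamma$, let $S_a$ be the union of the invariant hypersurfaces of $\F'$ at $a$ whose slopes are in $\Lambda$. It is a germ of analytic hypersurface with set of slopes $\Lambda$, since $\Lambda$ is a union of $f_i$-classes for every $i$. The initial form of an equation of $S_a$ has holomorphic coefficients. So, at the points $a'\in\Gamma$ close to $a$, the germ of $S_a$ is an invariant hypersurface with the same slopes, that is, it is $S_{a'}$. Hence the germs $S_a$ glue into a closed invariant hypersurface $S\subset\pi^{-1}(\BB)$. It does not contain the exceptional divisor, by property 4 of Proposition \ref{prop:gluing}. By Remmert's theorem, $\pi(S)$ is an invariant hypersurface through the origin, and $S$ is its strict transform.

Let $g_\Lambda$ be an equation of an irreducible component of the germ $\pi(S)$. By Proposition \ref{prop:slopes}, the set $\Lambda(g_\Lambda)\subset\Lambda$ is a non-empty union of orbits, and hence it is $\Lambda$. Finally, if $g$ is any formal invariant hypersurface, then $\Lambda(g)$ contains a finite orbit $\Lambda$. We get $g=g_\Lambda$, by statement 3 of Proposition \ref{prop:slopes}.
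\end{proof}

\subsection{A family without finite orbits}
\begin{lema}\label{lema:example}
Let $f(v)=v^2+1/v$. The functions
$$
f_1(u)=f(u-2),\qquad f_2(u)=f(u+2),\qquad f_3(u)=f(2+1/u)
$$
are admissible and all their orbits are infinite.
\end{lema}
\begin{proof}
The function $f$ has degree three and four simple critical points, namely $\infty$ and the roots of $2v^3=1$. So each fiber contains a non-critical point.

Take $v\in\C$ with $|v|\geq2$. The other two points $v',v''$ of its fiber satisfy $v'+v''=-v$ and $v'v''=-1/v$. Assume that $|v'|\geq|v''|$. Then $|v'|\geq|v|/2$, and hence
$$
|v'+v|=|v''|\leq2/|v|^2\leq1/2.
$$
In particular $|v'|\geq3/2$, and $v,v'$ are non-critical.

Let $u\in\C$. If $\operatorname{Re}u\leq0$, we take $v=u-2$ and we find a point $u'$ in the $f_1$-class of $u$ with $|u'-(4-u)|\leq1/2$. If $\operatorname{Re}u\geq0$, we take $v=u+2$ and we find a point $u'$ in the $f_2$-class of $u$ with $|u'+(4+u)|\leq1/2$. In both cases $|\operatorname{Re}u'|>|\operatorname{Re}u|$, so the orbit of $u$ is infinite. Finally, taking $v=2$, we see that the $f_3$-class of $\infty$ contains the point $1/(v'-2)\in\C$.
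\end{proof}

\section{Foliations Coming from Dimension Two}
The following result separates our examples from all the pull-backs of foliations on surfaces.

\begin{prop}\label{prop:surface}
A dicritically integrable germ $\F$ that comes from dimension two has an invariant hypersurface.
\end{prop}
\begin{proof}
Take $\rho:N\to\BB$ and $\phi:N\to Y$ as in Definition \ref{def:comes}. We can assume that $\rho^{-1}(0)$ is a divisor with a dicritical component $D_0$. For a regular point $x\in N$ of $\rho^*\F$, let $L_x$ be the germ of leaf through $x$.

It is enough to find a dicritical component $D$ of $\rho^{-1}(0)$ such that, for a generic $x\in D$, the germ $L_x$ is contained in a proper closed analytic subset $H$ of a neighborhood of $\rho^{-1}(0)$. Indeed, the irreducible component of $H$ containing $L_x$ is then an invariant hypersurface. It is not exceptional for $\rho$, since $x$ is generic and $L_x\not\subset D$. Its image by $\rho$ is an invariant hypersurface through the origin.

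If $\phi$ has generic rank one, it is constant on the leaves, and we take $D=D_0$ and $H=\phi^{-1}(\phi(x))$. Assume that $\phi$ has generic rank two and consider the compact analytic set $K=\phi(\rho^{-1}(0))$. We distinguish two cases.

\paragraph{Case a) $\dim K=2$.} Some component $D$ of $\rho^{-1}(0)$ is mapped onto $Y$. At a generic point $x\in D$, the restriction $\phi|_D$ is a submersion. The fibers of $\phi$ are tangent to the foliation, so a submersive local first integral at $x$ factors through $\phi$. Hence $D$ is dicritical and $\phi(L_x)=\phi(L_x\cap D)$ is a germ of curve. Since $\F|_D$ has a meromorphic first integral, $L_x\cap D$ is an open piece of a compact irreducible hypersurface $T$ of $D$. The map $\phi|_T$ has generic rank one, and so $\phi(T)$ is a compact curve containing $\phi(L_x)$. We take $H=\phi^{-1}(\phi(T))$.

\paragraph{Case b) $\dim K\leq1$.} Suppose that $\phi(D_0)$ is a point. We blow-up this point in $Y$ and we modify $N$, so that $\phi$ remains holomorphic. We still have $\dim K\leq1$. If the image of the strict transform of $D_0$ is again a point, the order along $D_0$ of the pull-back of a local area form of $Y$ has strictly decreased. Thus, after finitely many steps, $\phi(D_0)$ is a curve.

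Let $x\in D_0$ be generic. There are coordinates at $x$ and at $\phi(x)$ in which
$$
D_0=(x_2=0),\qquad K=(y_2=0),\qquad \phi=(x_1,x_2^k).
$$
The foliation is regular and transverse to $D_0$ at $x$, and a submersive first integral depends only on $(x_1,x_2)$. Then $L_x$ is a graph $x_1=\alpha(x_2)$. Its image is the branch $\Upsilon$ parametrized by $\tau\mapsto(\alpha(\tau),\tau^k)$, which meets $K$ only at $\phi(x)$. So a small representative of $\Upsilon$ is closed in a neighborhood of $K$, and we take $D=D_0$ and $H=\phi^{-1}(\Upsilon)$.
\end{proof}

\begin{teo}\label{teo:main}
For every $n\geq3$, there is a germ of foliation $\F$ on $(\C^n,0)$ such that:
\begin{enumerate}
\item It has no formal invariant hypersurface.
\item The transform $\pi^*\F$ has a local meromorphic first integral at each point, and $\F$ is dicritically integrable.
\item It does not come from dimension two and it is not transversely projective.
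\end{enumerate}
\end{teo}
\begin{proof}
We apply Theorem \ref{teo:realization} to the functions of Lemma \ref{lema:example}, and we obtain statements 1 and 2. Statement 3 follows from Proposition \ref{prop:surface} and Lemma \ref{lema:projective}.
\end{proof}

\begin{rem}
The three blocks in this example can be taken to be copies of $\mathcal B_f$, up to linear changes of the variables $z$. If we glue the same three germs without these changes, all the orbits are finite and we get infinitely many invariant hypersurfaces. Thus, the analytic types of the germs of $\pi^*\F$ at the points $a_i$ do not decide Thom's question.
\end{rem}

\section{Examples of Maximal Dimension}
This section is devoted to the proof of the following result.
\begin{teo}\label{teo:dimension}
For every $n\geq3$, there is a germ of foliation on $(\C^n,0)$ without formal invariant hypersurface that does not come from any dimension $m<n$.
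\end{teo}
We add a logarithmic block to the previous example. Fix complex numbers $\lambda_1,\ldots,\lambda_n$ linearly independent over $\mathbb Q$ and put $\lambda_0=-(\lambda_1+\cdots+\lambda_n)\neq0$.

\subsection{A logarithmic block}
Consider
$$
\Omega=X_0X_1\cdots X_n\sum_{j=0}^n\lambda_j\frac{dX_j}{X_j},\qquad \gamma_j(z)=z_0+(j+1)z_1,\quad j=0,\ldots,n.
$$
We have $\gamma^*\Omega=W\vartheta$, where $W$ has degree $n-1$. No $\gamma_j$ divides $W$, since $\lambda_j\neq0$. Moreover $W(1,0)=\sum_{j\geq1}j\lambda_j\neq0$. We put
$$
V_j^0=z_0^{n-j}z_1^j,\qquad V_j=V_j^0+z_0^n\xi_j,\qquad (\xi_0,\ldots,\xi_n)=(0,0,0,z_0,t_1,\ldots,t_{n-3}).
$$
Let $\Phi=s\gamma+W^2V$ and $\Phi^0=s\gamma+W^2V^0$. By Lemma \ref{lema:source}, the form $\Phi^*\Omega$ defines a block $\mathcal L$. Put $\mu=3n-3$, so that $W^2V^0$ has degree $\mu+1$.

\begin{lema}\label{lema:axial}
The block $\mathcal L$ is axial.
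\end{lema}
\begin{proof}
Assume that $g$ is a formal invariant hypersurface with $g(0,0,s)=s^k+\cdots$, where $k\geq1$. We give weight one to $z,t$ and weight $\kappa$ to $s$, and the same weights to their differentials. Let $\kappa$ be the largest number in $(0,\mu]$ for which $s^k$ has minimal weight among the monomials of $g$. The weighted initial form $g^0$ of $g$ is a polynomial, monic of degree $k$ in $s$. Taking initial forms, we see that $g^0$ divides $\omega^0\wedge dg^0$, where $\omega^0$ is the initial form of $\Phi^*\Omega$. So every irreducible factor $p$ of $g^0$ is invariant for $\omega^0$. We can take $p$ monic in $s$, of positive degree.

Suppose that $\kappa<\mu$. Then $\omega^0=s^{n+1}W\vartheta$, and $g^0\neq s^k$ by the maximality of $\kappa$. Take a factor $p\neq s$. It divides the coefficient $s^{n+1}Wz_0\,\partial p/\partial s$ of $dz_1\wedge ds$ in $\omega^0\wedge dp$, which is impossible.

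Suppose that $\kappa=\mu$. Then $\omega^0=(\Phi^0)^*\Omega$. A factor $p$ does not divide any $\Phi_j^0$, because $\gamma_j$ does not divide $W^2V_j^0$. Hence the form
$$
\sum_{j=1}^n\lambda_j\,d\log(\Phi^0_j/\Phi^0_0)
$$
restricts to zero on the hypersurface $R=(p=0)$. Let us take its residues on a nonsingular projective model of $R$. By the independence of $\lambda_1,\ldots,\lambda_n$, the functions $\Phi_j^0/\Phi_0^0$ have neither zeros nor poles there, so they are constant. Thus $\Phi^0(R)$ is contained in a vector line of $\C^{n+1}$. Since $p$ is monic in $s$, the hypersurface $R$ projects onto the $z$-plane. It follows that all the vectors $V^0(z)$ belong to the sum of this line and the plane $\gamma(\C^2)$. But these vectors span $\C^{n+1}$ and $n+1\geq4$. This is a contradiction.
\end{proof}

\begin{lema}\label{lema:corner}
There is a holomorphic germ $\chi:(\C^n,0)\to(\C^n,0)$ of generic rank $n$ such that $\chi^*\mathcal L$ is defined by $\sum_{j=1}^n\lambda_jdy_j/y_j$, in suitable coordinates $y_1,\ldots,y_n$.
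\end{lema}
\begin{proof}
Define $\chi(u,\sigma,\tau,t)$ by $z=(\tau,\tau u)$ and $s=\tau^\mu\sigma$, keeping $t$. We have $\Phi_j\circ\chi=\tau^{\mu+1}Y_j$, where
$$
Y_j=\sigma\big(1+(j+1)u\big)+W(1,u)^2(u^j+\xi_j)
$$
and now $\xi_3=\tau$. Put $w=W(1,0)^2\neq0$. At the origin, $Y_0=w$ and $Y_1=\cdots=Y_n=0$. The differentials at the origin
$$
dY_1=d\sigma+w\,du,\qquad dY_2=d\sigma,\qquad dY_j=d\sigma+w\,d\xi_j\quad(j\geq3)
$$
are independent. We take $y_j=Y_j/Y_0$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:dimension}}
\begin{lema}\label{lema:count}
Let $\eta=\sum_{j=1}^n\lambda_jdy_j/y_j$, with residues linearly independent over $\mathbb Q$. There are no holomorphic germs $\psi_1,\ldots,\psi_{n-1}$ at the origin such that $\Theta=d\psi_1\wedge\cdots\wedge d\psi_{n-1}\neq0$ and $\eta\wedge\Theta=0$.
\end{lema}
\begin{proof}
Assume that they exist. There is a nonzero vector field $\delta=\sum e_jy_j\,\partial/\partial y_j$, with $e_j$ holomorphic, that annihilates all the $\psi_i$. It satisfies $\sum\lambda_je_j=\eta(\delta)=0$. We order the monomials by degree and then lexicographically. Let $y^\beta$ be the smallest monomial occurring in $(e_1,\ldots,e_n)$ and let $c\in\C^n\setminus\{0\}$ be its coefficient. We have $\sum\lambda_jc_j=0$, so $c$ is not proportional to an integer vector. Hence the lattice $\Sigma=\{\alpha\in\mathbb Z^n;\ \langle c,\alpha\rangle=0\}$ has rank at most $n-2$.

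Let $P$ be a nonzero polynomial in $n-1$ variables. The series $P(\psi)$ is nonzero; let $y^\alpha$ be its smallest monomial. Looking at the coefficient of $y^{\alpha+\beta}$ in $\delta(P(\psi))=0$, we get $\alpha\in\Sigma$.

Let $\Delta\neq0$ be a maximal minor of the Jacobian matrix of $\psi$. By Cramer's rule, each product $\Delta\cdot(\partial_iP)(\psi)$ belongs to the ideal generated by the partial derivatives of $P(\psi)$. Thus $\ord P(\psi)\leq1+\ord\Delta+\ord(\partial_iP)(\psi)$. By induction on the degree,
$$
|\alpha|=\ord P(\psi)\leq(1+\ord\Delta)\deg P.
$$
The series $P(\psi)$ with $\deg P\leq k$ form a vector space of dimension $\binom{k+n-1}{n-1}$, and so they provide this number of distinct exponents $\alpha$. But $\Sigma$ has only $O(k^{n-2})$ points with $|\alpha|\leq(1+\ord\Delta)k$. This is a contradiction for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:dimension}]
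We apply Proposition \ref{prop:gluing} to the blocks $\mathcal B_{f_1},\mathcal B_{f_2},\mathcal B_{f_3}$ and $\mathcal L$, where $f_1,f_2,f_3$ are the functions of Lemma \ref{lema:example}. The four blocks are axial. By Proposition \ref{prop:slopes}, a formal invariant hypersurface of the resulting germ $\F$ would give a finite orbit of $f_1,f_2,f_3$. Hence there is none.

Assume that $\F$ comes from dimension $m<n$, by means of $\rho:N\to\BB$ and $\phi:N\to Y$. By Hironaka's Chow lemma \cite{Hir}, after shrinking $\BB$, the modification $\rho$ is dominated by the blowing-up of a nonzero coherent ideal $J$. Composing the map of Lemma \ref{lema:corner} with $\pi$, we obtain a germ $\chi_1:(\C^n,0)\to\BB$ of generic rank $n$ such that $\chi_1^*\F$ is defined by $\sum\lambda_jdy_j/y_j$.

Choose a vertex $\alpha$ of the Newton polyhedron of the nonzero ideal $\chi_1^*J$. Take linearly independent vectors $v_1,\ldots,v_n\in\mathbb Z_{>0}^n$ in the interior of its normal cone, and let $\chi_2$ be the monomial map $y_j=\prod_ix_i^{v_{ij}}$. The pull-back by $\chi_2$ of the ideal $\chi_1^*J$ is principal, generated by $y^\alpha\circ\chi_2$. Hence $\chi_1\circ\chi_2$ lifts to $N$. The pull-back of $\F$ by $\chi_1\circ\chi_2$ is defined by
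$$
\eta=\sum_{i=1}^n\langle v_i,\lambda\rangle\frac{dx_i}{x_i},\qquad\lambda=(\lambda_1,\ldots,\lambda_n),
$$
whose residues are again linearly independent over $\mathbb Q$.

Composing the lifting with $\phi$ and with a chart of $Y$, we get a holomorphic germ $\psi:(\C^n,0)\to\C^m$ with $\ker d\psi\subset\ker\eta$ at generic points. Take a maximal family of components of $\psi$ with generically independent differentials, and complete it with coordinate functions to a family of $n-1$ such germs. This family contradicts Lemma \ref{lema:count}.
\end{proof}

\end{document}
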